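# On constant mean curvature hypertori in Euclidean spaces of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n\ge 3$, the torus $T^n$ has infinitely many noncongruent constant mean curvature immersions into $\mathbb R^{n+1}$. This extends Wente's solution of Hopf's problem to all dimensions.

## 1. Introduction

In 1982, Hsiang [7] gave the first negative answer to Hopf's question of whether a closed hypersurface of $\mathbb R^{n+1}$ with constant mean curvature must be round. The answer is affirmative for embedded hypersurfaces [2] and for immersed two-spheres [6]. Hsiang's examples are $O(p)\times O(q)$-invariant spheres generated by plane curves. He left open the uniqueness of the generating curve through the origin, which was proved by Alencar, Garcia and Silva Neto [1].

Behind these works lies the problem of deciding which closed manifolds occur as constant mean curvature hypersurfaces. The main results in the literature are the following.

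* (i) For $n=2$, Wente [18] constructed tori, later classified in [17] and [3]. Kapouleas [12] obtained every higher genus.
* (ii) For $n\ge3$, closed examples arise from group actions which reduce the equation to an ordinary differential equation [7, 8, 10].
* (iii) Gluing methods have been extended to $n\geq 3$ by Jleli [11] and, for noncompact hypersurfaces, by Breiner and Kapouleas [4]. A closed hypersurface assembled from spheres and Delaunay necks is a connected sum of copies of $\mathbb S^1\times\mathbb S^{n-1}$.
* (iv) In round spheres, there are minimal hypertori $T^3\subset\mathbb S^4$ and $T^4\subset\mathbb S^5$; see Carlotto and Schulz [5].

These results leave open the direct analogue of Wente's theorem.

**Question.** *Does $T^n=\mathbb S^1\times\dots\times\mathbb S^1$ admit a constant mean curvature immersion into $\mathbb R^{n+1}$ for every $n$?*

We answer this question affirmatively.

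**Theorem 1.1.** *For every $n\ge3$ and $H>0$ there is a sequence of pairwise noncongruent smooth immersions $T^n\to\mathbb R^{n+1}$ with constant mean curvature $H$. Moreover,*

* *(i) their diameters tend to infinity, while their second fundamental forms remain bounded;*
* *(ii) each is invariant under a subtorus of $SO(n+1)$ of dimension $\lfloor (n+1)/2\rfloor-\lfloor\log_2(n+1)\rfloor$.*

In particular, closed aspherical hypersurfaces of constant mean curvature exist in every dimension. For the other space forms we have

**Theorem 1.2.** *Let $n\ge3$. For every sufficiently large $H$, both $\mathbb H^{n+1}$ and $\mathbb S^{n+1}$ contain immersed $n$-tori with constant mean curvature $H$. The number of noncongruent ones tends to infinity with $H$.*

**Remark 1.1.** A compact connected Lie group acting effectively on $T^n$ is a torus, and tori in $SO(n+1)$ have dimension at most $(n+1)/2$. Hence for $n\ge4$ no group action reduces the question to an ordinary differential equation.

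**Remark 1.2.** The proof starts from a Delaunay surface and rolls its periodic or flat directions into larger and larger circles. By the balancing principle of Korevaar, Kusner and Solomon [14], a direction can be bent only if the tension along it vanishes. To make this possible in $n-1$ orthogonal directions, we first apply about $\log_2 n$ times another operation, which we call a *drift*. It lets a circular cross-section open up and advance slowly, like a vortex ring under the binormal flow (see [13]).

The main difficulty is to preserve nondegeneracy each time a rotational symmetry is abandoned. We do this by showing that the symmetries account for all the small zeros of a Floquet determinant.

The weighted orbit spaces we use go back to Hsiang and Lawson [9]. Resonant parameter values must be avoided, as in [15], and the linear theory of nodoids is studied in [16]. Apart from standard elliptic and Fredholm theory, the proof is self-contained.

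## 2. Proof of Theorem 1.1

We normalize the sum of the principal curvatures to be $2$; a homothety then gives any $H$. For a symmetric or Hermitian form $Q$ we write $Q[v]=Q(v,v)$.

A *model* is a manifold $\mathcal M=(0,\infty)^d\times\mathbb R^c\times(\mathbb R^m/\Lambda)$, where $\Lambda$ is a lattice. In the coordinates $(r,z,\phi)$, it carries the volume form and the metric on covectors
$$
\mu=C\,r_1\cdots r_d\,dr\wedge dz\wedge d\phi,\qquad
|\xi|^2=|\xi_r|^2+|\xi_z|^2+\xi_\phi^TG\xi_\phi+\sum_{i=1}^d\frac{(W_i\cdot\xi_\phi)^2}{r_i^2}.\tag{2.1}
$$
Here $C>0$, $W_i\in\mathbb R^m$, and $G$ is a symmetric matrix. We require the metric to be positive definite only along the hypersurfaces considered. A vector $W$ is *rational* if $2\pi W\in\mathbb Q\Lambda$.

A *solution* is a codimension one immersion $X:\Sigma\to\mathcal M$ of a torus, with unit normal $\nu$, such that $\operatorname{div}_\mu\nu=2$ for a local unit extension of $\nu$. Equivalently, $X$ is a critical point of
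$$
J=\int_\Sigma dA-2\int_\Sigma\Omega,\qquad dA=\iota_\nu\mu,\quad d\Omega=\mu .
$$
If $d+c\ge2$, then $\Sigma$ is null-homologous and the choice of $\Omega$ is irrelevant. If $(d,c)=(1,0)$, we take $\Omega=\frac12Cr^2d\phi$.

The second variation of $J$ is $-\int uLu\,dA$, where the Jacobi operator $L$ is the weighted Laplacian plus a potential. Put $\nu_v=\langle v,\nu\rangle$. We call $X$ *nondegenerate* if $v\mapsto\nu_v$ is an isomorphism from the translations $\mathbb R^c\times\mathbb R^m$ onto $\ker L$.

Let $X$ be nondegenerate, and let $E$ be the $L^2$-orthogonal complement of $\ker L$ in a Hölder space of high order. Consider the immersions $X+u\nu+v$, where $u\in E$, $v$ is a translation, and the sum is taken in coordinates. Variations of $(u,v)$ produce every normal variation exactly once, and this remains true after small perturbations. Thus critical points of $J$ in $(u,v)$ are solutions, and they are smooth by elliptic regularity.

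Since $L$ is invertible on $E$, the implicit function theorem solves $\partial_uJ=0$, analytically in any analytic parameters. In particular:

$(*)$ *A nondegenerate solution persists, uniquely up to translations, under small translation invariant perturbations of the metric and of $\mu$.*

Varying only $G$, the value of $J$ defines an analytic function $F(G)$, the *energy* of $X$. It will always be positive. Define the symmetric matrix $S=S(G)$ by $2\,d\log F=\operatorname{tr}(S\,dG)$. Differentiating $dA$ with respect to $G$ gives
$$
F\,S(N,N')=\int_\Sigma\nu_N\,\nu_{N'}\,dA,\qquad N,N'\in\mathbb R^m. \tag{2.2}
$$

Our goal is a solution with $G=0$, for the following reason.

**Proposition 2.1.** *Suppose that $G=0$ and that the $W_i$ are rational and span $\mathbb R^m$. Then a solution lifts to a constant mean curvature immersion $T^{2d+c-1}\to\mathbb C^d\times\mathbb R^c$, invariant under a torus of dimension $d-m$.*

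*Proof.* Enlarge $\Lambda$ so that it contains the vectors $2\pi W_i$. This only composes $X$ with a covering map. Then $\chi(\theta)=\sum\theta_iW_i$ is a surjective homomorphism $T^d\to\mathbb R^m/\Lambda$. The map
$$
(r_1e^{i\theta_1},\dots,r_de^{i\theta_d},z)\longmapsto(r,z,\chi(\theta))\tag{2.3}
$$
is a Riemannian submersion which intertwines the Euclidean Laplacian with $\operatorname{div}_\mu\nabla$. Hence the pullback of $X$ satisfies $\operatorname{div}\nu=2$.

Let $T'\subset T^d$ be a subtorus on which $\chi$ is a covering, and let $T''$ be the identity component of $\ker\chi$. The map $\phi\circ X$ lifts to $T'$ on a finite connected cover $\Sigma'$ of $\Sigma$. The torus $\Sigma'\times T''$ maps to the pullback by a local diffeomorphism. ∎

We can also restore a single angle. Suppose that $c=0$, that $W_1$ is rational, and that (2.1) stays positive along $X$ without the term $i=1$. After enlarging $\Lambda$, the formulas
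$$
z=r_1e^{i\theta},\qquad \phi^{\rm new}=\phi-\theta W_1
$$
define a solution $\Sigma\times\mathbb S^1$ in a model with $c=2$ and one radial variable fewer. We call it the *unfolding* of $X$ along $r_1$. Dividing $C$ by $2\pi$ keeps $J$ unchanged. The unfolding is *helicoidal with pitch* $W=W_1$, meaning that
$$
z_1\nu_{z_2}-z_2\nu_{z_1}=\nu_W. \tag{2.4}
$$

Next we define two operations on a positive analytic function $F$ near a base point $G_0$.

* A *drift*, with vector $N_1\in\mathbb R^m$, uses the variable and the function
$$
\hat G=\begin{pmatrix}G+a^2bb^T&a^2b\\a^2b^T&a^2\end{pmatrix},\qquad
f=a\rho_1F\Big(G+\frac{N_1N_1^T}{\rho_1^2}\Big)-\rho_1^2,
$$
where $a>0$ and $b\in\mathbb R^m$. For a drift we put $j=1$.
* A *bending*, simple ($j=1$) or double ($j=2$), with vectors $N_1,\dots,N_j$, uses
$$
\hat G=G,\qquad f=\rho_1\cdots\rho_j\,F\Big(G+\sum_{i\le j}\frac{N_iN_i^T}{\rho_i^2}\Big).
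$$

The data of an operation include a base point $(\hat G_0,\rho^0)$ with $\rho_i^0>0$. There we require that the argument of $F$ be $G_0$, that $f>0$, and that $\rho^0$ be a nondegenerate critical point of $f$ in $\rho$. The *output* is the critical value $\hat F(\hat G)$, an analytic function near $\hat G_0$.

These operations can be realized geometrically.

**Proposition 2.2.** *Let $X$ be a nondegenerate solution with $c=2$ and matrix $G_0$, and consider an operation on its energy. For a drift, assume that $d=0$ and that $\int_\Sigma dt\wedge d\phi\ne0$ for some circle-valued function $t$ on $\Sigma$.*

*Then, for small $\varepsilon_1,\dots,\varepsilon_j>0$ and $\hat G$ near $\hat G_0$, there is a nondegenerate solution $X_\varepsilon$ in a model with matrix $\hat G$ and $j$ new radial variables $\hat r_i$, whose vectors are $N_i/\varepsilon_i$. This model has $(\hat c,\hat m)=(0,m+1)$ for a drift and $(2-j,m)$ for a bending. The energy of $X_\varepsilon$ is analytic in $(\varepsilon,N,\hat G)$ across $\varepsilon=0$, where it equals $\hat F$.*

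*Proof.* Write $X+u\nu=(r,z,\phi)$, with $u\in E$, and put $\hat r_i=z_i+\rho_i/\varepsilon_i$.

For a bending, keep the other coordinates and multiply $C$ by $\varepsilon_1\cdots\varepsilon_j$. In the coordinates $(r,z,\phi)$, the new model is obtained by replacing $\mu$ and $G_0$ with
$$
\prod_{i\le j}(\rho_i+\varepsilon_iz_i)\,\mu\qquad\text{and}\qquad G+\sum_{i\le j}\frac{N_iN_i^T}{(\rho_i+\varepsilon_iz_i)^2}.
$$

For a drift, rescale $t:\Sigma\to\mathbb R/\tau\mathbb Z$ so that $C\int dt\wedge d\phi=1$. Identify $N_1$ with $(N_1,0)$, and put
$$
\hat\phi=(\phi+az_2b,\ az_2+\varepsilon_1t),\qquad \hat\Lambda=\Lambda\oplus\varepsilon_1\tau\mathbb Z,\qquad \hat\mu=C\varepsilon_1\hat r_1\,d\hat r_1\wedge d\hat\phi,
$$
with $d\hat\phi_{m+1}$ as the first factor of $d\hat\phi$. By Stokes' theorem, $C\int_\Sigma d\hat\phi=\varepsilon_1$. Therefore
$$
2\int_\Sigma\hat\Omega=\rho_1^2+C\int_\Sigma(2\rho_1z_1+\varepsilon_1z_1^2)\,d\hat\phi .
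$$

In both cases the new functional $J_\varepsilon(u,\rho)$ is analytic across $\varepsilon=0$. Moreover, $J_0$ is given by the formula for $f$, with $F$ replaced by the old functional $J(u)$ for the same matrix. Thus $(0,\rho^0)$ is a nondegenerate critical point of $J_0$, and it continues analytically in the parameters.

For $\varepsilon_i>0$, varying $\rho_i$ is the same as translating $z_i$. The remaining translations preserve $J_\varepsilon$. Hence the critical point is a solution, and those remaining translations form exactly the kernel of its second variation. ∎

To iterate, we must unfold $X_\varepsilon$ and know that the result is nondegenerate. Consider the following conditions at the base point.

* (R0) $G_0-\rho_1^{-2}N_1N_1^T+\sum_i r_i^{-2}W_iW_i^T$ is positive definite along $X$.
* (R1) The Hessian of $f$ in $N_1$ is nondegenerate.
* (R2) The Hessian of $f$ in $(\rho_2,N_1)$ is nondegenerate.
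* (R3) $S(N_1,W)\ne0$.

**Proposition 2.3.** *In Proposition 2.2, suppose that the operation is either*

* *a drift satisfying (R0) and (R1), or*
* *a double bending satisfying (R0)–(R3), where $X$ is helicoidal with pitch $W$.*

*Let $\hat G(\varepsilon)$ be analytic, with $\hat G(0)=\hat G_0$. Then almost every small positive $\varepsilon$ has the following property. If $(N',\hat G')$ is close enough to $(N,\hat G(\varepsilon))$ and $N_1'/\varepsilon_1$ is rational, the unfolding along $\hat r_1$ of the corresponding solution $X_\varepsilon$ is nondegenerate.*

*Proof.* **Step 1: separation of variables.** Write $\theta=\varepsilon_1x$. In the coordinates of $\hat{\mathcal M}\times\mathbb R_x$, the unfolding is $X_\varepsilon\times\mathbb R$, and the volume form is a constant multiple of $\hat\mu\wedge dx$. The metric is obtained from that of $\hat{\mathcal M}$ by the replacement
$$
\frac{(N_1\cdot\xi_\phi)^2}{(\rho_1+\varepsilon_1z_1)^2}\ \longmapsto\ \frac{(\xi_x+N_1\cdot\xi_\phi)^2}{(\rho_1+\varepsilon_1z_1)^2}.\tag{2.5}
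$$
It is positive definite by (R0). Its Jacobi operator sends $e^{i\omega x}w$ to $e^{i\omega x}L(\omega,\varepsilon)w$, where $L(\omega,\varepsilon)$ is elliptic and self-adjoint on $\Sigma$. This family is analytic across $\varepsilon=0$ and is defined without any rationality assumption.

The angular Fourier modes correspond to $\omega=l\varepsilon_1$, $l\in\mathbb Z$. Proposition 2.2 settles $l=0$, and the translations of the new plane belong to $l=\pm1$. It remains to prove, for almost every small $\varepsilon$, that
$$
\dim_{\mathbb C}\ker L(\pm\varepsilon_1,\varepsilon)=1,\qquad \ker L(l\varepsilon_1,\varepsilon)=0\quad(|l|\ge2).\tag{2.6}
$$
Indeed, $-L(\omega,\varepsilon)$ is positive for large $|\omega|$, locally uniformly in the parameters. So for fixed $\varepsilon$ only finitely many $l$ matter, and (2.6) is an open condition in $(N,\hat G)$.

**Step 2: reduction to a matrix.** In the formulas of Proposition 2.2, replace $X+u\nu$ by $X+u(x)\nu+v(x)$, where $v=(v_1,v_2,v_\phi)\in\mathbb R^{2+m}$. The functional of the swept hypersurface has the form
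$$
\int\mathcal L(u,\dot u,\dot v,\rho+\varepsilon v;\varepsilon)\,dx,\qquad \varepsilon v:=(\varepsilon_iv_i)_{i\le j},
$$
with $\mathcal L$ analytic. Its second variation along $e^{i\omega x}(u,v)$ is the Hessian of $\mathcal L$ evaluated on $(u,i\omega u,i\omega v,\varepsilon v)$.

For small $(\omega,\varepsilon)$ the block in $u\in E$ is invertible. Eliminating $u$ leaves a Hermitian form on $\mathbb C^{m+2}$,
$$
M(\omega,\varepsilon)[v]=B(\omega,\varepsilon)[(i\omega v,\varepsilon v)],\qquad \ker M\cong\ker L(\omega,\varepsilon).\tag{2.7}
$$
Here $B$ is an analytic Hermitian matrix with $B(-\omega,\varepsilon)=\overline{B(\omega,\varepsilon)}$. The matrix $B(0,0)$ is the Hessian in $(p,\rho)$ of the critical value over $u$ of $\mathcal L(u,0,p,\rho;0)$.

This critical value is explicit. A constant velocity $p=(p_z,p_\phi)$ turns the term (2.5) into $\rho_1^{-2}((N_1-p_\phi)\cdot\xi_\phi-p_z\cdot\xi_z)^2$. Complete the square in $\xi_z$. After shearing $\phi$ by a linear function of $z$ and making a linear change of $z$, we have a model again. Consequently the critical value is obtained from $f$ by the substitutions
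$$
N_1\mapsto N_1-p_\phi,\qquad \rho_1\mapsto\sqrt{\rho_1^2+|p_z|^2},\tag{2.8}
$$
the term $-\rho_1^2$ of a drift being left unchanged.

Since $f_{\rho_1}=0$, the block of $B(0,0)$ in $p$ is $2I_2\oplus f_{N_1N_1}$ for a drift, and $0\oplus f_{N_1N_1}$ for a bending.

**Step 3: $\det M(\omega,0)$ vanishes at $\omega=0$ to order exactly $2m+2+2j$.** For a drift this follows from (2.7) and (R1). For a double bending,
$$
M(\omega,0)=\omega^2\begin{pmatrix}\omega T+O(\omega^2)&O(\omega)\\O(\omega)&f_{N_1N_1}+O(\omega)\end{pmatrix},\tag{2.9}
$$
where $T$ is a purely imaginary Hermitian $2\times2$ matrix. Such a matrix is invertible unless it is zero. It therefore suffices to show that $T\ne0$.

Rescale $x$, $N_1$ and the volume form so that $\rho_1=1$ and the area element is $dA\,dx$. In the coordinates $(r,\phi-xN_1,z,x)$, the ambient space splits off the Euclidean factor $\mathbb R^3_{z,x}$, and $\nu_x=\nu_{N_1}$. Put
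$$
\zeta=z_1+iz_2,\qquad w_0=\nu_{z_1}+i\nu_{z_2},\qquad w_1=\zeta\nu_x,\qquad D=\langle\nabla x,\nabla\,\cdot\,\rangle,
$$
where gradients are taken on $\Sigma\times\mathbb R$. Then $|\nabla x|^2=1-\nu_x^2$ and $D\zeta=-\nu_xw_0$.

Translations and rotations of $\mathbb R^3$ show that $w_0$ and $xw_0-w_1$ are Jacobi fields. Let $w=w_0-i\omega w_1$, so that
$$
e^{i\omega x}w=e^{i\omega x}(1-i\omega x)\,w_0+i\omega e^{i\omega x}(xw_0-w_1).
$$
The product rule gives
$$
L(e^{i\omega x}w)=\omega^2\Big(\operatorname{div}(e^{i\omega x}w_1\nabla x)+e^{i\omega x}\big(Dw_1-|\nabla x|^2w_0\big)\Big),\tag{2.10}
$$
with the weighted divergence. Integrating by parts,
$$
-\int_\Sigma\bar w\,L(\omega,0)w\,dA=\omega^2\!\int_\Sigma\Big(w_1\big(D\bar w-i\omega|\nabla x|^2\bar w\big)-\bar w\big(Dw_1-|\nabla x|^2w_0\big)\Big)dA .\tag{2.11}
$$
The coefficient of $\omega^3$ is
$$
i\!\int_\Sigma\!\Big(w_1D\bar w_1-\bar w_1Dw_1+|\nabla x|^2(\bar w_1w_0-w_1\bar w_0)\Big)dA
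=-2\!\int_\Sigma\!\nu_x(z_1\nu_{z_2}-z_2\nu_{z_1})\,dA.
$$
By (2.4) and (2.2) this equals $-2F\,S(N_1,W)$, which is nonzero by (R3).

Now write $w=u+\nu_v$, with $u\in E\otimes\mathbb C$ and $v=(1,i,0)+O(\omega)$. By (2.10), $u$ is within $O(\omega^2)$ of the critical point used to define $M[v]$. Hence (2.11) equals $M(\omega,0)[v]+O(\omega^4)$. By (2.9), this is $\omega^3T[(1,i)]+O(\omega^4)$. Thus $T\neq0$.

**Step 4: counting zeros.** By Step 3 and Rolle's theorem, for small $\varepsilon$ the real function $\det M(\cdot,\varepsilon)$ has at most $2m+2+2j$ zeros, with multiplicity, in a fixed interval about $0$.

Take $\varepsilon_1>0$ small and, for a bending, take $\varepsilon_2=0$. By (2.7), the rows and the columns belonging to $(v_2,v_\phi)$ each carry a factor $\omega$. So $\omega=0$ is a zero of order at least $2m+2$.

Translations of the new plane give an element $y_1$ of $\ker L(\varepsilon_1,\varepsilon)$. For a bending with $\varepsilon_2=0$, rotations mixing that plane with the $z_2$-axis give a second element $y_2$:
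$$
y_1=\nu_{\hat r_1}+\frac{i\,\nu_{N_1}}{\varepsilon_1\hat r_1},\qquad y_2=\varepsilon_1(\hat r_1\nu_{z_2}-z_2y_1).
$$
As $\varepsilon_1\to0$, these converge to the independent functions $\nu_{z_1}+i\nu_{N_1}/\rho_1$ and $\rho_1\nu_{z_2}$. Thus each of $\omega=\pm\varepsilon_1$ is a zero of order at least $j$.

These zeros exhaust the count. For a drift, the zeros $\pm\varepsilon_1$ are therefore simple, which proves the first part of (2.6). In both cases, for each fixed $|l|\ge2$, the operator $L(l\varepsilon_1,\varepsilon)$ is invertible at the points just considered once $\varepsilon_1$ is small enough.

**Step 5: generic parameters.** For fixed $|l|\ge2$, the map $\varepsilon\mapsto L(l\varepsilon_1,\varepsilon)$ is an analytic family of Fredholm operators of index zero. It is defined on a ball independent of $l$, and it is invertible somewhere in that ball. By the analytic Fredholm theorem it is invertible outside a null set. Taking the union over $l$ proves the second part of (2.6).

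It remains to treat $l=\pm1$ for a bending. Restrict $M(\varepsilon_1,\varepsilon)$ to $\{v_1=0\}$, and put $\varepsilon_1=\varepsilon_2=s$. By (2.7) and (2.8), as $s\to0$ the form $s^{-2}M$ tends to the Hessian of $f$ in $(\rho_2,N_1)$, evaluated on $(v_2,-iv_\phi)$. This limit is nondegenerate by (R2). So a minor of order $m+1$ is a nonzero analytic function of $\varepsilon$, and the kernel has dimension one almost everywhere. Conjugation gives $l=-1$. ∎

The iteration starts from the Delaunay surfaces. For $\eta\in(0,1)\cup(1,\infty)$, put $\Delta(y)=\sqrt{1+\eta^2+2\eta\cos y}$. The profile curve, parametrized by arc length $s$, has radius $\varrho$ and height $h$ given by
$$
\varrho=\tfrac12\Delta(2s),\qquad h'=\frac{1+\eta\cos2s}{\Delta(2s)} .
$$
The principal curvatures are $1\pm(1-\eta^2)/(4\varrho^2)$. The vertical period $\ell$ satisfies
$$
\ell=\int_0^\pi\frac{1+\eta\cos y}{\Delta}\,dy,\qquad \frac{d\ell}{d\eta}=-\eta\int_0^\pi\frac{\sin^2y}{\Delta^3}\,dy<0.\tag{2.12}
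$$
We have $\ell>0$, since the integrand is positive for $\eta<1$ and $\ell\to0$ as $\eta\to\infty$. With $\phi=h/\ell$ we obtain a solution in $\mathbb R^2\times\mathbb R/\mathbb Z$ with $G=\ell^{-2}$. Along this family, define
$$
\sigma=GS,\qquad k=-S^2\,\frac{dG}{dS}.
$$

**Proposition 2.4.** *The Delaunay solutions have positive energy, and they are nondegenerate for all but countably many $\eta$. The function $\sigma$ extends continuously to $(0,\infty)$, with limits $0$ and $2$ at the ends. No nonzero polynomial in $(\sigma,k)$ vanishes for uncountably many $\eta$.*

*Proof.* On each angular mode $l$, the Jacobi equation is an ordinary differential equation of second order. For $l=0$, it is solved by the vertical translation and by the variation of $\eta$. The latter is not periodic, because $d\ell/d\eta\ne0$. For $|l|=1$, it is solved by a horizontal translation and by a rotation. The latter is not periodic, because $\ell\ne0$.

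The second fundamental form satisfies
$$
\varrho^2|A|^2=2h'^2+\eta^2-1\le1+\eta^2 .
$$
So the modes $|l|\ge2$ have no kernel if $\eta^2<3$. By the analytic Fredholm theorem on $(1,\infty)$, each has a kernel only for a discrete set of $\eta$.

Stationarity of $J$ under dilations of $z$ gives $2F=\int h'^2dA>0$. By (2.2), $F\sigma=\int\varrho'^2dA$. Hence $\sigma=2I_1/I_2$, where
$$
I_1=\int_0^\pi\frac{\eta^2\sin^2y}{\Delta}\,dy,\qquad I_2=\int_0^\pi\frac{(1+\eta\cos y)^2}{\Delta}\,dy.
$$
This gives the two limits. The $\eta$-derivatives of both integrands are bounded near $\eta=1$. At $\eta=1$ we find $I_1=4/3$, $I_2=8/3$, $I_1'=2$ and $I_2'=0$. So $\sigma$ is $C^1$ there, with $\sigma(1)=1$ and $\sigma'(1)=3/2$.

On the other hand, (2.12) shows that $-d\ell/d\eta$ is comparable to $|\log|\eta-1||$ as $\eta\to1$. Therefore $\gamma=d\log\sigma/d\log G$ tends to zero more slowly than any power of $|\sigma-1|$.

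Since $k=\sigma/(1-\gamma)$, a polynomial relation between $\sigma$ and $k$ gives a nonzero polynomial relation $Q(\sigma,\gamma)=0$. If it holds for uncountably many $\eta$, then by analyticity it holds on all of $(0,1)$ or all of $(1,\infty)$. Dividing by a power of $\sigma-1$, we may assume that $Q(1,\cdot)\not\equiv0$. Then $Q(1,\gamma)=O(|\sigma-1|)$, a contradiction. ∎

What remains is a finite-dimensional problem: to reach $G=0$ by operations satisfying (R0)–(R3). We solve it with a Legendre transform. If $G\mapsto S$ is a local diffeomorphism, we say that $F$ has the *potential*
$$
P(S)=2\log F-\operatorname{tr}(SG),\qquad\text{so that}\qquad \nabla P=-G.
$$
Its Hessian $K=D^2P$ is nondegenerate. We ignore additive constants in $P$, and we identify forms with operators using the inner product $\operatorname{tr}(YY')$. For a Delaunay solution, $S^2P''=k$.

For a positive definite matrix $S$, let $\delta_\alpha(S)$ be the quotient of its leading principal minors of orders $\alpha$ and $\alpha-1$. For a unit vector $q$, let $A_q[Y]=(q^TYq)^2$, and let $\Pi_q$ be the orthogonal projection onto $\{qw^T+wq^T:w\in\mathbb R^m\}$.

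**Proposition 2.5.** *Let $F$ have potential $P$, with $S$ positive definite.*

*(i) Choose linear coordinates in which $S=I$ at the base point. Consider a bending with $\rho_i^0=1$ and unit vectors $N_i=q_i$. If $K-\sum A_{q_i}$ is nondegenerate, the bending is defined. Its output has base point $G_0-\sum q_iq_i^T$, the same $S$, and a potential with Hessian $K-\sum A_{q_i}$.*

*(ii) For this bending, (R1) holds if $K-\Pi_{q_1}$ is nondegenerate. Condition (R2) holds if $K-A_{q_2}$ and $K-A_{q_2}-\Pi_{q_1}$ are nondegenerate.*

*(iii) A drift with $N_1=0$ is defined and satisfies (R1). Its output has potential $2P(\hat S'/2)-2\log\delta_{m+1}(\hat S)$, where $\hat S'$ is the leading $m\times m$ block of $\hat S$.*

*(iv) Consider a critical point of the function $f$ of a drift, with $\lambda=S[N_1]/\rho_1^2\in(0,1)$, and put $\kappa=2/(1+\lambda)$. Let*
$$
\Psi(\hat S,\kappa)=\kappa P(\hat S'/\kappa)-\kappa\log\delta_{m+1}(\hat S)+(2-\kappa)\log\hat S'[N_1]+\psi(\kappa),
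$$
*where $\psi'(\kappa)=\log\big((2-\kappa)(\kappa-1)^2/\kappa\big)$. Suppose that $\Psi_{\kappa\kappa}\ne0$ and that $D^2\Psi$ is nondegenerate, at the point $\hat S$ given by (2.14) below. Then the drift is defined, and its output has as potential the critical value of $\Psi$ in $\kappa$.*

*Proof.* (i) Use $(S,\rho)$ as coordinates instead of $(\hat G,\rho)$. Since $f_{\rho_i}=(f/\rho_i)(1-S[N_i]/\rho_i^2)$, the critical set is cut out transversally and is parametrized by $S$. On it,
$$
\hat G=-\nabla\Big(P+\sum_i\log S[N_i]\Big),\qquad 2\,d\log f=\operatorname{tr}(S\,d\hat G).
$$
The critical point in $\rho$ is nondegenerate exactly when $\hat G$ is a local coordinate on this set. Since $D^2\log S[q]=-A_q$ at $S=I$, the assertion follows.

(ii) For any vector $q$, differentiating twice at $t=0$ gives
$$
\frac1F\frac{d^2}{dt^2}F\big(G_0-qq^T+(q+tw)(q+tw)^T\big)=|w|^2+(q\cdot w)^2-\tfrac12K^{-1}[qw^T+wq^T].\tag{2.13}
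$$
If $|q|=1$, the right side is $\frac12(I-K^{-1})[qw^T+wq^T]$. This form is nondegenerate exactly when
$$
\det(I-\Pi_qK^{-1}\Pi_q)=\frac{\det(K-\Pi_q)}{\det K}\ne0 .
$$
This proves the claim about (R1). For (R2), first eliminate $\rho_2$ using (i).

(iii) and (iv). To $(\hat G,\rho_1)$ associate $S$, $\lambda$, $\kappa$, and the symmetric matrix $\hat S$ determined by
$$
\hat S'=\kappa S,\qquad \hat S\binom b1=\binom{0}{\kappa/a^2}.\tag{2.14}
$$
Then $\delta_{m+1}(\hat S)=\kappa/a^2$, and $\nabla\delta_{m+1}=\binom b1\binom b1^T$. We have $f_{\rho_1}=aF(1-\lambda)-2\rho_1$. On the critical set, $f=a\rho_1F/\kappa>0$ and
$$
2\,d\log f=\kappa\operatorname{tr}(S\,dG)+2\kappa\,\frac{da}a=\operatorname{tr}(\hat S\,d\hat G).
$$

If $N_1=0$, then $\kappa=2$ and $\hat F=a^2F^2/4$. The map $\hat G\mapsto\hat S$ in (2.14) is locally invertible, and substitution gives the stated potential. Condition (R1) follows from (2.13) with $q=0$.

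If $0<\lambda<1$, then $(\hat G,\rho_1)\mapsto(\hat S,\kappa)$ is a local diffeomorphism, because $S,a,b,\rho_1,G$ can be recovered in turn. In these coordinates,
$$
\hat G=-\nabla_{\hat S}\Psi,\qquad \Psi_\kappa=2\log\frac{aF(1-\lambda)}{2\rho_1}.
$$
So the critical set is $\{\Psi_\kappa=0\}$, and we conclude as in (i). ∎

A *plan* is a finite chain of operations, each applied to the output of the previous one, with the following properties.

* (a) It consists of drifts followed by bendings. All bendings except possibly the last are double, and the final base point is $0$.
* (b) Each drift has $\hat G_0>0$ and satisfies (R1). Each bending except the last satisfies (R1)–(R3), where $W$ is the vector $N_1$ of the preceding operation.
* (c) The vectors of the last bending, together with the vectors $N_2$ of the other bendings, span $\mathbb R^m$.

**Proposition 2.6.** *Let $n\ge3$, and define $m$ by $2^m\le n+1<2^{m+1}$. The energy of some nondegenerate Delaunay solution admits a plan with $m-1$ drifts, whose bendings use $n-1$ vectors in total.*

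*Proof.* Define $\kappa$ as a function of $\eta$ by
$$
2^{m-2}\kappa\,(\sigma+2)=n+1.\tag{2.15}
$$
The value $\kappa=2$ corresponds to a value of $\sigma$ in $[0,2)$. By Proposition 2.4, there is an open interval of $\eta$ on which $\kappa$ is less than $2$ and as close to $2$ as we wish. We work in such an interval and discard countably many $\eta$ as needed. In particular, we assume that the Delaunay solution is nondegenerate and that $k$ is finite and nonzero. Let $P_1$ be its potential.

**Step 1: the drifts.** In every drift take $a=1$ and $b=0$ at the base point, so that all base matrices are diagonal. First apply $m-2$ drifts with $N_1=0$. By Proposition 2.5(iii), the resulting potential is
$$
2^{m-2}P_1(S_{11}/2^{m-2})-\sum_{\alpha=2}^{m-1}2^{m-\alpha}\log\delta_\alpha(S).
$$
At $S=I$, the first and second derivatives of $\log\delta_\alpha$ in the direction $Y$ are
$$
Y_{\alpha\alpha}\qquad\text{and}\qquad -Y_{\alpha\alpha}^2-2\sum_{\beta<\alpha}Y_{\alpha\beta}^2 .
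$$

For the last drift, put $\lambda=(2-\kappa)/\kappa$ and $\rho_1=F(1-\lambda)/2$. Take $N_1$ parallel to $e_1$, with $S[N_1]=\lambda\rho_1^2$. After normalizing $S$ to $I$ by a diagonal change of coordinates, the form (2.13) with $q=\sqrt\lambda\,e_1$ is diagonal. Its entries are
$$
1+\lambda-\frac{2\lambda}{2^{m-2}k}\qquad\text{and}\qquad 1-\frac{\lambda}{2^{m-\alpha}}\quad(2\le\alpha<m).
$$
By Proposition 2.4, (R1) holds for all but countably many $\eta$.

Dropping the hats, the function in Proposition 2.5(iv) is
$$
\Psi=2^{m-2}\kappa P_1\Big(\frac{S_{11}}{2^{m-2}\kappa}\Big)-\kappa\sum_{\alpha=2}^m2^{m-\alpha}\log\delta_\alpha(S)+(2-\kappa)\log S_{11}+\tilde\psi(\kappa).
$$
Here $\tilde\psi''=\psi''+(2^{m-1}-2)/\kappa$ is a rational function which tends to $-\infty$ as $\kappa\uparrow2$.

Normalize the new $S$ to $I$ by a diagonal change of coordinates. The new base point $-\nabla_S\Psi$ becomes $\operatorname{diag}(g_1,\dots,g_m)$, with
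$$
g_1=2^{m-2}\kappa\sigma-(2-\kappa),\qquad g_\alpha=2^{m-\alpha}\kappa\quad(\alpha\ge2).
$$
By (2.15), its trace is $n-1$. For variations $Y$ of $S$ and $\kappa y$ of $\kappa$,
$$
\begin{aligned}
D^2\Psi[(Y,y)]={}&2^{m-2}\kappa k\,(Y_{11}-y)^2-(2-\kappa)Y_{11}^2-2\kappa yY_{11}+\kappa^2\tilde\psi''y^2\\
&+\sum_{\alpha\ge2}g_\alpha\Big(Y_{\alpha\alpha}^2-2yY_{\alpha\alpha}+2\sum_{\beta<\alpha}Y_{\alpha\beta}^2\Big).
\end{aligned}\tag{2.16}
$$
Again by Proposition 2.4, we may assume that $\Psi_{\kappa\kappa}\ne0$.

**Step 2: the bending vectors.** Define small angles $\vartheta_\alpha>0$ by $2\sin^2\vartheta_\alpha=2^{m-\alpha}(2-\kappa)$. Take the following unit vectors:

* $n+1-2^m$ copies of $e_1$;
* $2^{m-\alpha+1}-2$ copies of $e_\alpha$, for $2\le\alpha\le m$;
* the two vectors $q_\alpha^\pm=\cos\vartheta_\alpha\,e_\alpha\pm\sin\vartheta_\alpha\,e_1$, for $2\le\alpha\le m$.

There are $n-1$ of them, say $q_1,\dots,q_{n-1}$. The matrix $\sum q_iq_i^T$ is diagonal, has entries $g_\alpha$ for $\alpha\ge2$, and has trace $n-1$. Hence
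$$
\sum_iq_iq_i^T=\operatorname{diag}(g_1,\dots,g_m).\tag{2.17}
$$
The $q_\alpha^\pm$ span $\mathbb R^m$, so this matrix is positive definite.

Group the vectors into double bendings, with a final simple bending if $n$ is even. Condition (c) involves $\lfloor(n+1)/2\rfloor\ge2^{m-1}\ge2(m-1)$ positions, so we can place all the $q_\alpha^\pm$ in those positions. Then (c) holds, and the first vector of every nonfinal bending is a coordinate vector.

**Step 3: nondegeneracy.** By Proposition 2.5, the last drift and all the bendings are defined, and the required conditions (R1) and (R2) hold, provided that $D^2\Psi-R$ is nondegenerate for each of the finitely many forms
$$
R=\sum_{i\in I}A_{q_i}\qquad\text{and}\qquad R=\sum_{i\in I}A_{q_i}+\Pi_{q_l}.
$$
Here $I$ is any set of indices, and $q_l$ is a coordinate vector with $l\notin I$. Each such form satisfies
$$
0\le R[Y]\le\sum_{i=1}^{n-1}A_{q_i}[Y]+2\sum_{\beta<\alpha}Y_{\alpha\beta}^2 .
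$$
On the subspace $\{Y_{11}=y=0\}$ we have
$$
\sum_iA_{q_i}[Y]=\sum_{\alpha\ge2}\Big(\big(g_\alpha-\tfrac12\sin^22\vartheta_\alpha\big)Y_{\alpha\alpha}^2+2\sin^2(2\vartheta_\alpha)\,Y_{1\alpha}^2\Big).
$$
On that subspace, therefore,
$$
D^2\Psi-R\ \ge\ \frac12\sum_{\alpha\ge2}\sin^2(2\vartheta_\alpha)\,Y_{\alpha\alpha}^2+2\sum_{\beta<\alpha}\big(g_\alpha-1-\sin^22\vartheta_\alpha\big)Y_{\alpha\beta}^2 .
$$
This is positive definite for $\kappa$ near $2$, since $g_\alpha\ge\kappa$. On the vector $(Y,y)=(e_1e_1^T,1)$ the form $D^2\Psi-R$ is negative, since $\tilde\psi''<0$. Consequently its restriction to the hyperplane $\{Y_{11}=y\}$ is nondegenerate.

The number $k$ enters (2.16) only through the rank one term $(Y_{11}-y)^2$. It follows that
$$
\det(D^2\Psi-R)=U(\kappa)\,k+V(\kappa),
$$
where $U$ and $V$ are algebraic functions and $U\ne0$. By (2.15) and Proposition 2.4, this determinant vanishes for at most countably many $\eta$. Fix an $\eta$ outside all the exceptional sets. By (2.17), the final base point is $0$.

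**Step 4: condition (R3).** We need $e_1$ and the first vectors of the nonfinal bendings, taken in order, to have nonzero consecutive inner products. An arbitrarily small change of those first vectors achieves this.

We restore (2.17) by moving the $q_\alpha^\pm$. This is possible because the map $(q_\alpha^\pm)\mapsto\sum q_\alpha^\pm(q_\alpha^\pm)^T$, defined on unit vectors, is a submersion to the symmetric matrices of trace $2(m-1)$. Indeed, a symmetric matrix orthogonal to the image of its differential has every $q_\alpha^\pm$ as an eigenvector. These vectors span $\mathbb R^m$ and no two are orthogonal, so the matrix is scalar. All the other conditions are open. ∎

**Conclusion of the proof of Theorem 1.1.** Plans are stable in the following sense. Suppose that the initial function depends analytically on parameters, and keep the vectors of the operations fixed. By the implicit function theorem, the successive outputs depend analytically on the parameters, on fixed neighborhoods of the base points. Prescribing $0$ as the last base point then determines all the earlier ones, analytically in the parameters. Conditions (b) and (c) are open.

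Start with the Delaunay solution and the plan of Proposition 2.6. We carry out the operations one at a time, maintaining the following properties.

* The current solution is nondegenerate and helicoidal, has $c=2$, and has rational vectors $W_i$.
* The unused operations lead from its energy and its matrix to the base point $0$.
* These operations satisfy (b), with the current pitch used in the first instance of (R3). They satisfy (c) once the current $W_i$ are included.

Suppose that the next operation is not the last. For a drift, (R0) follows from $\hat G_0>0$. For a bending, the current matrix is $\sum\rho_i^{-2}N_iN_i^T$, summed over all unused vectors, so (R0) follows from (c).

The function $t$ needed for a drift is the angle of rotation. This is clear for the Delaunay solution. After a previous drift it follows from $\int_\Sigma d\hat\phi\ne0$.

Apply Proposition 2.2. By stability, the later operations can be applied to the energy of $X_\varepsilon$, and they determine an analytic base point $\hat G(\varepsilon,N)$. Choose a small $\varepsilon$ given by Proposition 2.3. Then perturb the vectors $N_i$ of the present operation so that the $N_i/\varepsilon_i$ are rational, and move $\hat G(\varepsilon,N)$ accordingly. If this perturbation is small enough, the unfolding of $X_\varepsilon$ along $\hat r_1$ is nondegenerate. It is a torus, it is helicoidal with pitch $N_1/\varepsilon_1$, and it has all the properties listed above.

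For the last bending, apply Proposition 2.2 with $\hat G=0$, again perturbing the $N_i$ so that the $N_i/\varepsilon_i$ are rational. Each bending vector has increased $2d+c$ by one, so now $2d+c=n+1$ and $c\in\{0,1\}$. We have a nondegenerate solution with $G=0$, whose vectors $W_i$ are rational and span $\mathbb R^m$. Proposition 2.1 gives a constant mean curvature immersion $T^n\to\mathbb R^{n+1}$, invariant under a torus of dimension $d-m$. This proves existence and (ii).

Finally, let $\varepsilon\to0$ in the last bending only. In the coordinates $z_i$ and $\theta_i/\varepsilon_i$, the ambient metric, the submersion (2.3) and $X_\varepsilon$ converge smoothly, so the second fundamental forms stay bounded.

At every stage the periods of $\phi$ on $\Sigma$ span $\mathbb R^m$. Hence each angle $\theta_i$ takes every value on the lifted torus. Its diameter is therefore at least $2\min\hat r_1$, which tends to infinity. This proves (i), and a subsequence consists of pairwise noncongruent immersions. ∎

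## 3. Proof of Theorem 1.2

Theorem 1.2 follows from the nondegeneracy of the final solutions constructed above.

*Proof of Theorem 1.2.* Write $\mathbb R^{n+1}=\mathbb C^d\times\mathbb R^c$, with $c\in\{0,1\}$ and coordinates $(w,z)$. For $\delta\in\mathbb R$, the metric
$$
g_\delta=\frac{|dw|^2+(1-\delta|w|^2/4)^2\,|dz|^2}{(1+\delta|w|^2/4)^2}
$$
has constant sectional curvature $\delta$ on the simply connected region $|\delta||w|^2<4$. This region immerses isometrically into the simply connected space form of curvature $\delta$.

The coefficients of $g_\delta$ depend only on $|w|$. Through (2.3), the metric $g_\delta$ and its volume form therefore induce a metric and a volume form on the final model. These are translation invariant and analytic in $\delta$, and they reduce to (2.1) at $\delta=0$.

By $(*)$, each of our final solutions persists for all small $|\delta|$. The proof of Proposition 2.1 lifts it to an immersed $n$-torus whose principal curvatures with respect to $g_\delta$ have sum $2$. Rescaling the ambient curvature to $\pm1$ gives mean curvature $H=2/(n\sqrt{|\delta|})$, which takes every sufficiently large value.

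Given any finite number of the Euclidean tori with distinct diameters, the argument applies to all of them at once. Their diameters remain distinct for small $|\delta|$. Hence the number of noncongruent examples tends to infinity with $H$. ∎
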